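\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\SSS}{\mathbb S^2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\dd}{\mathfrak d}
\newcommand{\DD}{\mathbf D}

\title{Non-uniqueness after Blowup for the Schr\"odinger Map Equation}
\author{Claude}
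\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a Schr\"odinger map from $\RR^3$ to the sphere with smooth initial data of finite energy can have several continuations past its first singularity. The continuations are classical solutions away from a single point of space-time, they are continuous in the energy space, and they conserve energy. The singularity is the pinching of a tube whose cross-sections are harmonic maps of degree $k$. To leading order, the complex radius of the tube solves the linear Schr\"odinger equation. The map determines this radius only up to a $k$th root of unity, and uniqueness is lost because the root can be chosen separately on the two sides of the pinch.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the Cauchy problem for Schr\"odinger maps $u\colon\RR^3\times I\to\SSS$,
\begin{equation}\label{eq:SM}
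\partial_tu=u\times\Delta u .
\end{equation}
This is the Landau--Lifshitz equation for an isotropic ferromagnet without damping. Smooth solutions conserve the energy $\frac12\int|\nabla u|^2\,dx$, which in three dimensions is supercritical for the scaling $u(x,t)\mapsto u(\kappa x,\kappa^2t)$. Sulem, Sulem and Bardos~\cite{SSB} constructed local smooth solutions and global weak solutions of finite energy, that is, distributional solutions of $\partial_tu=\sum_j\partial_j(u\times\partial_ju)$. For smooth data that are small in the critical Sobolev norm, the smooth solution is global~\cite{BIKT}. The problem of finding singularities was posed by Ding~\cite{Ding}. In two dimensions, singular solutions of finite energy were constructed in~\cite{MRR,Perelman}, see also~\cite{JXYZ}, and self-similar ones of infinite energy in~\cite{GSZ}.

The weak solutions of~\cite{SSB} exist beyond any singular time, but they are obtained by compactness. This leaves open whether smooth initial data determine the evolution once a singularity has occurred. We prove that they do not, even among solutions that conserve energy and are classical except at one point.

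\begin{theorem}[Informal version of Theorem~\ref{thm:main}]
For every $N\ge2$ there are $T>0$ and $N$ weak solutions of~\eqref{eq:SM} on $\RR^3\times[-T,T]$ with the same smooth, finite energy data at time $-T$. They are classical away from $(0,0)$, where they blow up, they are continuous in $H^1$, and they have constant energy. They agree for $t\le0$ and are pairwise distinct for every $t>0$.
\end{theorem}

By scaling, the energy can be taken arbitrarily small. Before the blowup the solutions lie in every Sobolev space. After it we obtain regularity $H^{18/5}\subset C^2$, and we do not claim that they return to $H^\infty$.

The closest earlier results concern dissipative equations. Weak solutions are not unique for certain singular data for the harmonic map heat flow~\cite{Coron} and for the Landau--Lifshitz equation with damping~\cite{AS}. For the two-dimensional heat flow, Topping~\cite{Topping} obtained non-uniqueness by reattaching a bubble. Angenent, Ilmanen and Vel\'azquez followed a backward self-similar solution of a parabolic flow by several forward ones, see~\cite{Ilmanen}, and our solutions have this general shape. In the opposite direction, the corner singularities of the binormal flow, which is the one-dimensional form of~\eqref{eq:SM}, have a unique continuation in the class considered by Banica and Vega~\cite{BV}.

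\subsection{Pinching tubes and their continuation}

Write $x=(y,z)\in\RR^2\times\RR$, $\zeta=y_1+iy_2$ and $r=|y|$, and let
\[
\cS(w)=\frac{(2\operatorname{Re}w,\,2\operatorname{Im}w,\,1-|w|^2)}{1+|w|^2},\qquad u_\infty=\cS(\infty).
\]
For $b\in\mathbb C\setminus\{0\}$, the map $\cS(b^k/\zeta^k)$ is a harmonic map of the plane concentrated at radius $|b|$. If $b$ depends slowly on $(z,t)$, we obtain a tube around the $z$-axis. For $k\ge2$ this tube solves~\eqref{eq:SM} to leading order when
\begin{equation}\label{eq:lin}
Db=0,\qquad D=i\partial_t+\partial_z^2 .
\end{equation}
This is an instance of the moduli space approximation of Manton and Ward~\cite{Manton,Ward}. For an even integer $p$ we take the polynomial solution $b$ of~\eqref{eq:lin} with $b(z,0)=z^p$. It is self-similar and vanishes only at $(0,0)$. The tube therefore pinches at the origin, with a neck of length $|t|^{1/2}$ and width $|t|^{p/2}$. A similar anisotropic singularity was constructed for the semilinear heat equation in~\cite{CMR}.

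\subsection{Non-uniqueness at the time of pinching}

The map depends on $b$ only through $b^k$. While the tube is connected, this ambiguity is a global factor and has no effect. At $t=0$ the tube has two components. If $\omega^k=1$, then the solution $b^\omega$ of~\eqref{eq:lin} for $t>0$ with
\begin{equation}\label{eq:bomega}
b^\omega(z,0)=\begin{cases}z^p&z>0,\\ \omega z^p&z<0\end{cases}
\end{equation}
describes the same map at time zero as $b$ does, and a different one afterwards. Geometrically, the two halves of the tube reconnect with a relative twist.

For $\omega\ne1$ the datum~\eqref{eq:bomega} is not smooth, and $b^\omega$ has an oscillating tail of size $(t/|z|)^p$ and phase $z^2/4t$. This tail runs into the thick part of the tube, where~\eqref{eq:lin} no longer applies. It is too large to be treated as an error, and we have to follow it out to infinity.

\subsection{Proof strategy and organization of the paper}

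We first construct accurate approximate solutions and then solve the equation starting from the singular time, as in~\cite{Merle,KST,Perelman}. Section~\ref{sec:approx} carries out the second step and proves the main theorem. The $L^2$ norm of a perturbation can grow only through the failure of the map to be horizontally conformal, and for our tubes this failure stays bounded. As a result, it suffices to have an error slightly smaller than the power $7/2$ of the width of the neck.

Section~\ref{sec:profiles} introduces the profiles and two ODE lemmas. Section~\ref{sec:backward} constructs an approximate solution for $t<0$ to infinite order. Section~\ref{sec:neck} constructs the forward approximate solutions near the neck, and Section~\ref{sec:tail} continues their tails by geometric optics.

\begin{remark}
The parameters are chosen in the following order. First $p$ is a sufficiently large multiple of $4$. Then $k\ge4000p$ is large in terms of $p$ and $N$, and finally $T$ is small. Implicit constants may depend on $p$, $k$ and the number of derivatives taken. In contrast, the exponent in a factor $t^{-C}$ is an absolute constant, independent of $p$ and $k$, which may increase from line to line. We write $O(t^\infty)$ for a function that is $O(|t|^n)$ for all $n$, together with its derivatives. We fix an even cutoff $0\le\chi\le1$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$.
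\end{remark}

\section{Non-uniqueness from approximate solutions}\label{sec:approx}

Let $H^q_*$ be the set of maps into $\SSS$ with $u-u_\infty\in H^q(\RR^3)$. We use the standard local theory~\cite{SSB,DW,McGahagan}: data in $H^\infty_*$ give a unique maximal solution in $C(I,H^\infty_*)$, which conserves energy and can be continued as long as its $H^{10}$ norm is bounded. We put
\[
\cF(u)=\partial_tu-u\times\Delta u,\qquad
\Gamma(u)=\sum_j\partial_ju\otimes\partial_ju-\tfrac12|\nabla u|^2(I-u\otimes u).
\]
Thus $\Gamma(u)$ is symmetric and trace-free on the tangent plane at $u$.

\begin{lemma}\label{lem:L2}
Let $u\in H^\infty_*$ and $V\in H^\infty(\RR^3,\RR^3)$, and put $\nu=u\cdot V$. Then
\[
\Big|\int V\cdot(u\times\Delta V)\,dx\Big|\lesssim\big(\|\Gamma(u)\|_\infty\|V\|_2+\|\nabla u\|_\infty\|\nabla\nu\|_2+\|\Delta u\|_\infty\|\nu\|_2\big)\|V\|_2 .
\]
\end{lemma}

\begin{proof}
The integral equals $-\sum_j\int V\cdot(\partial_ju\times\partial_jV)$. Splitting $V$ and $\partial_jV$ into tangential and normal parts gives
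\[
V\cdot(\partial_ju\times\partial_jV)=\nu\,(u\times\partial_ju)\cdot\partial_jV-(\partial_j\nu-\partial_ju\cdot V)\,V\cdot(u\times\partial_ju).
\]
We integrate the first term by parts and use $\sum_j(\partial_ju\cdot V)\,V\cdot(u\times\partial_ju)=V\cdot\Gamma(u)(V\times u)$.
\end{proof}

Applied to time derivatives, this gives control of high Sobolev norms without an exponential loss.

\begin{lemma}\label{lem:high}
Let $m\ge10$ be even, and let $u\in C([t_1,t_2],H^\infty_*)$ be a solution such that $\sup_t\|\nabla u\|_{W^{2,\infty}}+\int\|\Gamma(u)\|_\infty\,dt\le K$. Then
\[
\|\nabla u(t_2)\|_{H^{m-1}}\lesssim_{m,K}\Big(1+\int_{t_1}^{t_2}\|\partial_tu\|_{W^{1,\infty}}\,dt\Big)^m\|\nabla u(t_1)\|_{H^{m-1}} .
\]
\end{lemma}

\begin{proof}
Put $n=m/2$, $\phi=\partial_tu$, $V=\partial_t^nu$, $W=\Delta\partial_t^{n-1}u$ and $X=\|\nabla u\|_{H^{m-2}}$. We use the Gagliardo--Nirenberg product inequality
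\begin{equation}\label{eq:GN}
\Big\|\prod_i\partial^{\beta_i}g_i\Big\|_2\lesssim\sum_i\|g_i\|_{H^B}\prod_{l\ne i}\|g_l\|_\infty,\qquad B=\sum_i|\beta_i|.
\end{equation}
Call a \emph{remainder} any sum of products of spatial derivatives of $u$ that have total order at most $m$ and at least two differentiated factors. By~\eqref{eq:GN} with $g_i=\nabla u$, remainders are $O(X)$ in $L^2$. By the equation and $|u|=1$, the quantities
\[
V-(u\times)^n\Delta^nu,\qquad u\cdot\Delta^nu,\qquad V-u\times W,\qquad u\cdot W
\]
are remainders. Interpolation then shows that $Z=\|V\|_2^2+\|\nabla u\|_2^2$ is comparable to $\|\nabla u\|_{H^{m-1}}^2$.

Count a time derivative as two spatial ones. We claim that a product of two derivatives of $\phi$, each of order at most $m-3$ and of total order at most $m-2$, is $O(\|\phi\|_{W^{1,\infty}}X)$ in $L^2$. Indeed, by $\partial_t\phi=u\times\Delta\phi+\phi\times\Delta u$, it is a sum of terms $\partial^\beta\phi\,\partial^{\beta'}\phi\prod_i\partial^{\beta_i}u$ of total order at most $m-2$, with $|\beta|\le|\beta'|\le m-3$. If $|\beta|\le1$, we estimate $\partial^\beta\phi$ in $L^\infty$. After substituting $\phi=u\times\Delta u$, what is left has order at most $m-1$ or is a remainder. If $|\beta|\ge2$, we apply~\eqref{eq:GN} to $\nabla\phi$, $\nabla\phi$ and copies of $\nabla u$, with $B\le m-4$.

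Now consider
\[
\partial_tV=u\times\Delta V+n\,\phi\times W+\sum_{i=2}^{n-1}\binom ni\partial_t^iu\times\Delta\partial_t^{n-i}u+V\times\Delta u
\]
and take the inner product with $V$. The last term drops out, and the claim applies to the sum. For the second term we use $(u\times W)\cdot(\phi\times W)=-(u\cdot W)(\phi\cdot W)$. For the first we use Lemma~\ref{lem:L2}, noting that the claim applies to $u\cdot V=-\frac12\sum_{0<i<n}\binom ni\partial_t^iu\cdot\partial_t^{n-i}u$ and to its gradient. Hence
\[
Z'\lesssim\|\Gamma(u)\|_\infty Z+\|\phi\|_{W^{1,\infty}}XZ^{1/2}.
\]
By interpolation and conservation of energy, $X\lesssim Z(t_1)^{\kappa/2}Z^{(1-\kappa)/2}$ with $\kappa=1/(m-1)$. Gr\"onwall's inequality for $Z^{\kappa/2}$ finishes the proof.
\end{proof}

\begin{definition}\label{def:approx}
Let $\Lambda(t)=|t|^{p/2}$. A map $U\in C^1((0,T],H^\infty_*)$ is an \emph{approximate solution of order $(m,a)$} if $\|\Gamma(U)\|_\infty\lesssim1$, $\|\cF(U)\|_2\lesssim\Lambda^a$ and
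\begin{equation}\label{eq:A1}
\|\nabla^j(U-u_\infty)\|_{L^2\cap L^\infty}+|t|\,\|\nabla^j\partial_tU\|_{L^2\cap L^\infty}\lesssim\Lambda^{-j},\qquad0\le j\le m .
\end{equation}
The same definition is used on $[-T,0)$.
\end{definition}

\begin{theorem}[Exact solutions]\label{thm:exact}
Let $U$ be an approximate solution of order $(400,3.7)$. After decreasing $T$, there is a solution $u$ of~\eqref{eq:SM} such that $u-U$ is continuous with values in $H^{18/5}$ and tends to zero in this space as $t\to0$. If $U$ is of order $(m,a)$ for all $m$ and $a$, the same holds in $H^\infty$.
\end{theorem}

\begin{proof}
Reversing time and reflecting the sphere in a plane through $u_\infty$ preserves~\eqref{eq:SM}, so we may assume $t>0$. We use an interpolation argument of Bona--Smith type~\cite{BS}. Let $m=400$, $a=3.7$, $t_n=2^{-n}T$ and $\Lambda_n=\Lambda(t_n)$. Let $u_n$ equal $U$ for $t\le t_n$ and solve~\eqref{eq:SM} for $t\ge t_n$, and put $d_n=u_n-u_{n-1}$. We show by induction on $n$ that $u_n$ exists up to time $T$ and that
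\begin{equation}\label{eq:boot}
\|d_n(t)\|_{H^{8/5+j}}\le\Lambda_n^{2-j+1/20},\qquad j=0,1,2,3 .
\end{equation}
Assume this for smaller indices, and for the index $n$ on some interval $[t_n,t_*]$. The constants below do not depend on $n$, $t_*$ or $T$. Since $d_i(t)=0$ for $t\le t_i$, summation and Sobolev embedding give, on this interval,
\[
\|\nabla^j(u_n-U)\|_\infty\lesssim\Lambda(t)^{2-j}\quad(j\le2),\qquad\|\nabla^3(u_n-U)\|_\infty\lesssim\Lambda_n^{-1}.
\]
By~\eqref{eq:A1} we have $\|\cF(U)\|_{H^{m-2}}\lesssim\Lambda^{-m}$, and interpolation with the $L^2$ bound gives $\|\cF(U)\|_{W^{1,\infty}}\lesssim1$. Comparing $u_n\times\Delta u_n$ with $U\times\Delta U=\partial_tU-\cF(U)$, we obtain
\[
\|\Gamma(u_n)\|_\infty\lesssim1,\qquad\|\partial_tu_n\|_\infty+\Lambda_n\|\nabla\partial_tu_n\|_\infty\lesssim t^{-1}.
\]
After rescaling space by $\Lambda_n$ and time by $\Lambda_n^2$, Lemma~\ref{lem:high} yields
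\begin{equation}\label{eq:highn}
\|\nabla u_n\|_{H^{m-1}}\lesssim|\log t_n|^m\Lambda_n^{-m}.
\end{equation}

The difference satisfies $\partial_td_n=u_n\times\Delta d_n+d_n\times\Delta u_{n-1}-\mathbf 1_{[t_n,t_{n-1}]}\cF(U)$ and $u_n\cdot d_n=\frac12|d_n|^2$. Lemma~\ref{lem:L2} and~\eqref{eq:boot} thus give
\[
\frac d{dt}\|d_n\|_2\lesssim\|d_n\|_2+\Lambda_n^a,\qquad\text{and hence}\qquad\|d_n\|_2\lesssim\Lambda_n^a .
\]
Interpolating with~\eqref{eq:highn} for $u_n$ and $u_{n-1}$, we get
\begin{equation}\label{eq:interp}
\|d_n\|_{H^q}\lesssim|\log t_n|^q\Lambda_n^{a-q-aq/m},\qquad0\le q\le m .
\end{equation}
For $q\le23/5$ we have $aq/m<0.043$. So~\eqref{eq:interp} strictly improves~\eqref{eq:boot} when $T$ is small, and~\eqref{eq:highn} allows the solution to be continued. This closes the induction.

The map $u=U+\sum_nd_n$ has the required properties. Under the stronger hypothesis,~\eqref{eq:interp} holds for all large even $m$ and all $a$ on the same time interval, which gives convergence in $H^\infty$.
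\end{proof}

We can now state the main theorem precisely and deduce it from the approximate solutions in Theorems~\ref{thm:backward} and~\ref{thm:forward}.

\begin{theorem}\label{thm:main}
Let $N\ge2$. There are integers $p,k$, a time $T>0$ and weak solutions $u^0,\dots,u^{N-1}$ of~\eqref{eq:SM} in $C([-T,T],H^1_*)$ with the following properties.
\begin{enumerate}
\item[(i)] They coincide for $t\le0$, belong to $C([-T,0),H^\infty_*)$ and satisfy $\|\nabla u^j(t)\|_\infty\simeq|t|^{-p/2}$ as $t\to0_-$.
\item[(ii)] They belong to $C((0,T],H^{18/5}_*)$. The functions $u^j$, $\partial_tu^j$, $\nabla u^j$ and $\nabla^2u^j$ are continuous away from $(0,0)$, and the energy is constant on $[-T,T]$.
\item[(iii)] They are pairwise distinct at each $t\in(0,T]$. With $\omega=e^{2\pi ij/k}$, locally uniformly in $(y,z)$,
\begin{equation}\label{eq:limit}
\lim_{t\to0_+}u^j(t^{p/2}y,t^{1/2}z,t)=\cS\big(b^\omega(z,1)^k/\zeta^k\big).
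\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Take $k$ so large that Theorem~\ref{thm:forward} applies to $\omega=e^{2\pi ij/k}$ for all $0\le j<N$. For $t<0$, let $u^j$ be the solution that Theorem~\ref{thm:exact} associates with $U^\flat$. For $t>0$, let it be the one associated with $U^\omega$. Set $u^j(0)=U^\flat(0)$.

Both approximate solutions converge to $U^\flat(0)$ in $H^1$ and in $C^2_{\rm loc}(\RR^3\setminus\{0\})$ as $t\to0$, and $H^{18/5}\subset C^2$. This gives the stated continuity and shows that $u^j$ is a weak solution across $t=0$. The energy is conserved on each side of $t=0$ and is continuous, so it is constant. The blowup rate and~\eqref{eq:limit} are inherited from the approximate solutions. Finally, by Lemma~\ref{lem:profiles},
\[
b^\omega(0,1)^k=\Big(\frac{1+\omega}2\Big)^kb(0,1)^k=(-1)^j\cos^k(\pi j/k)\,b(0,1)^k .
\]
These numbers are distinct for $0\le j<N<k/2$. Hence the solutions are distinct for all small $t>0$.
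\end{proof}

\section{Backward and forward profiles}\label{sec:profiles}

For $u=\cS(w)$ we have
\[
\cF(u)=-d\cS_w\Big[i\Big(i\partial_tw+\Delta w-\frac{2\bar w\,\nabla w\cdot\nabla w}{1+|w|^2}\Big)\Big],\qquad|\Gamma(u)|\simeq\frac{|\nabla w\cdot\nabla w|}{(1+|w|^2)^2},
\]
where the dot product is complex bilinear. We take $w=G/\zeta^k$, with $G$ radial in $y$ and non-zero on the axis. Then $u$ is a smooth function of $(\zeta^k,G)\in\mathbb C^2\setminus\{0\}$, homogeneous of degree zero. With $\dd=r^{-1}\partial_r$, the expression in the inner parentheses is $E(G)/\zeta^k$, where
\begin{gather*}
E(G)=L_0G-2M(G)Q(G),\qquad L_0=D+(r\partial_r+2-2k)\dd,\\
M(G)=\frac{\bar G}{r^{2k}+|G|^2},\qquad Q(G)=G_z^2+r^2(\dd G)^2-2kG\,\dd G .
\end{gather*}
In particular,
\begin{equation}\label{eq:sizes}
|\cF(u)|\simeq\frac{r^k|E(G)|}{r^{2k}+|G|^2},\qquad|\Gamma(u)|\simeq\frac{r^{2k}|Q(G)|}{(r^{2k}+|G|^2)^2}.
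\end{equation}

For a function $B(z,t)$ we define the corrected tube
\[
G_1[B]=B^k+r^2g,\qquad g=\tfrac k4B^{k-2}B_z^2 .
\]
A direct computation gives
\begin{equation}\label{eq:identity}
E(G_1[B])=kB^{k-1}DB+r^2\big(Dg-2M(G_1[B])\,q\big),\qquad Q(G_1[B])=r^2q,
\end{equation}
where $q=2(B^k)_zg_z+4(1-k)g^2+r^2g_z^2$. The first identity explains~\eqref{eq:lin}. The factor $r^2$ in the second is what keeps $\Gamma$ bounded. Note that $G_1[\omega B]=G_1[B]$ when $\omega^k=1$.

We use the notation
\[
\rho=(z^4+t^2)^{1/4},\qquad\theta=\frac{z^2}{4t},\qquad\vartheta=\Big(\frac t{\rho^2}\Big)^p,\qquad b=\sum_{j=0}^{p/2}\frac{p!\,(it)^jz^{p-2j}}{j!\,(p-2j)!},\qquad\lambda=|b| .
\]

\begin{lemma}\label{lem:profiles}
We have $\lambda\simeq\rho^p$. For $t>0$ and $|\omega|=1$ there is a smooth, homogeneous solution $b^\omega$ of~\eqref{eq:lin} with data~\eqref{eq:bomega} and $b^\omega(0,t)=\frac{1+\omega}2b(0,t)$. With $\omega_+=1$ and $\omega_-=\omega$, it satisfies for $\pm z\ge0$
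\[
b^\omega=\omega_\pm b\,(1+e^{i\theta}c_\pm),\qquad|(t\partial_t)^l(\rho\partial_z)^jc_\pm|\le C_{p,j,l}\,|\omega-1|\,\vartheta .
\]
\end{lemma}

\begin{proof}
For $t\ne0$, the polynomial $b$ is a non-zero multiple of the Hermite polynomial $H_p(z/\sqrt{-4it})$. The zeros of $H_p$ are real and non-zero. Hence $b$ vanishes only at the origin, and the first claim follows by homogeneity.

Rotating the contour in the Fresnel integral shows that the solution with data $z^p\mathbf 1_{z<0}$ is $e^{i\theta}A$, where
\[
A(z,t)=\frac{e^{i\pi p/4}}{\sqrt{4\pi t}}\int_0^\infty\exp\Big(-\frac{v^2}{4t}+e^{3\pi i/4}\frac{zv}{2t}\Big)v^p\,dv .
\]
For $z\ge0$ the integrand decays exponentially on the scale $v\simeq t/\rho$. Hence $A$ and its derivatives with respect to $t\partial_t$ and $\rho\partial_z$ are $O((t/\rho)^p)$. Since $p$ is even, $e^{i\theta}(A(z,t)+A(-z,t))=b$. We take
\[
b^\omega=b+(\omega-1)e^{i\theta}A(z,t)=\omega b-(\omega-1)e^{i\theta}A(-z,t).\qedhere
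\]
\end{proof}

From now on we only consider $\omega$ with $\omega^k=1$ and $|\omega-1|\le1/(2C_{p,0,0})$, so that $|c_\pm|\le1/2$.

The linearization of $E$ in the $y$-variables at a constant $G=B^k\ne0$ is
\[
\cH_B=\Big(r\partial_r+2-2k+\frac{4k|B|^{2k}}{r^{2k}+|B|^{2k}}\Big)\dd=\frac1{\mu_B}\partial_r\mu_B\partial_r,\qquad\mu_B=\frac{r^{2k+1}}{(r^{2k}+|B|^{2k})^2}.
\]
In the next two lemmas, a \emph{symbol of order $\gamma$} is a smooth radial function with $|\partial_y^\beta f|\lesssim(r+|B|)^{\gamma-|\beta|}$. The estimates are uniform in $B$.

\begin{lemma}\label{lem:inverse}
Let $f$ be a symbol of order $\gamma\ge0$. Assume either that $\gamma>2k-2$, or that $\gamma<2k-2$ and $\int_0^\infty\mu_Bf\,dr=0$. Then
\[
\cH_B^{-1}f:=\int_0^r\frac1{\mu_B(r')}\int_0^{r'}\mu_Bf\,dr''\,dr'
\]
is a symbol of order $\gamma+2$, and $\dd\cH_B^{-1}f$ is a symbol of order $\gamma$. If $B$ and $f$ depend on parameters, then bounds for the parameter derivatives of $\log B$ and $f$ pass to these functions according to the product rule.
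\end{lemma}

\begin{proof}
By scaling we may take $|B|=1$. For $r\le2$ we write
\[
\dd\cH_B^{-1}f=(1+r^{2k})^2\int_0^1v^{2k+1}(1+v^{2k}r^{2k})^{-2}f(vy)\,dv .
\]
For $r\ge1$ we have $\mu_B\simeq r^{1-2k}$, and the inner integral is $O(r^{\gamma+2-2k})$. When $\gamma<2k-2$ we see this by replacing $\int_0^r$ with $-\int_r^\infty$. Derivatives are estimated by differentiating these formulas.
\end{proof}

\begin{lemma}\label{lem:resolvent}
Let $f$ be a symbol of order zero and $\kappa>0$. Then $(\cH_B-\kappa^2)\phi=f$ has a unique bounded smooth radial solution, and $\kappa^2\phi$ and $\dd\phi$ are symbols of order zero, uniformly in $\kappa$. Parameter derivatives behave as in Lemma~\ref{lem:inverse}, with $\log\kappa$ treated like $\log B$.
\end{lemma}

\begin{proof}
Take $|B|=1$. On radial functions, $\cH_B$ is the Laplacian of $\RR^{2k+2}$ plus a smooth drift that decays like a symbol of order $-1$. The maximum principle gives existence, uniqueness and $\kappa^2|\phi|\le\sup|f|$.

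Consider a ball of radius $\ell=(1+r)/4$ around a given point. If $\kappa\ell\le1$, interior estimates at scale $\ell$ give the symbol bounds for $\kappa^2\phi$. If $\kappa\ell\ge1$, the function $\phi+\sum_{j<n}\kappa^{-2-2j}\cH_B^jf$ solves the equation with right-hand side $\kappa^{-2n}\cH_B^nf=O((\kappa\ell)^{-2n})$. An exponential barrier shows that it is $O(\kappa^{-2}(\kappa\ell)^{-2n})$ on the half ball. Interior estimates at scale $1/\kappa$, with $n$ large, again give the symbol bounds.

Now $\cH_B\phi=f+\kappa^2\phi$ is a symbol of order zero. It has mean zero with respect to $\mu_B$ because $\mu_B\phi_r\to0$ at infinity, so Lemma~\ref{lem:inverse} bounds $\dd\phi$. Finally, in the variable $y/|B|$ the parameters enter only through $f$ and $\kappa|B|$. Parameter derivatives therefore solve equations of the same form.
\end{proof}

\section{Backward solution}\label{sec:backward}

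In this section we solve $E(G)=0$ to infinite order at the origin for $t\le0$. There are two relevant regions, $r\simeq\rho^p$ and $r\gtrsim\rho$, and we improve the error in each of them in turn. Let
\[
\sigma=(|x|^4+t^2)^{1/4},\qquad s=(r^2+\sigma^{2p})^{1/2},\qquad\tau=s/\sigma,\qquad\eta=\sigma^p/s .
\]
Near the origin, $s\simeq r+\rho^p$, both $\tau$ and $\eta$ are bounded, and $\tau\eta=\sigma^{p-1}$. For a weight $w$ we write $\phi\in\cO(w)$ if $\phi$ is smooth away from the origin and
\[
|\partial_y^\beta\partial_z^j\partial_t^l\phi|\lesssim w\,s^{-|\beta|}\sigma^{-j-2l}
\]
for small $\sigma$. Scalar functions are always radial in $y$, so that $\dd$ maps $\cO(w)$ to $\cO(s^{-2}w)$. Put
\[
w_{A,B}=\sigma^{pk}\tau^A\eta^B,\qquad\cE^{A,B}=\cO(\sigma^{-2}w_{A,B}),\qquad\cK^{A,B}=\{\phi\in\cO(w_{A,B}):\dd\phi\in\cE^{A,B}\}.
\]
These classes decrease as $A$ or $B$ increases, and $\cO(w_{A+2,B})\subset\cK^{A,B}$. We abbreviate $G_1=G_1[b]$, $\cH=\cH_b$, $\mu=\mu_b$ and $\cL=E'(G_1)$. Then $G_1\in\cK^{0,0}$, and $E(G_1)\in\cE^{2,0}$ by~\eqref{eq:identity}. To avoid integer exponents we fix
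\[
\iota=\frac1{1000p},\qquad A_0=2-\iota,\qquad B_0=-2\iota .
\]

\begin{lemma}\label{lem:mapping}
The following hold for both signs of $t$.
\begin{enumerate}
\item[(a)] $L_0\colon\cK^{A,B}\to\cE^{A,B}$ and $\cL-L_0\colon\cK^{A,B}\to\cE^{A,B+2k}$.
\item[(b)] $\cL-\cH\colon\cO(w_{A+2,B})\to\cE^{A+2,B}$.
\item[(c)] If $\Psi\in\cK^{A_0,B_0}$, then $E''(G_1+\Psi)\colon\cK^{A,B}\times\cK^{A',B'}\to\cE^{A+A',B+B'+2k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bilinear form associated with $Q$ maps $\cK^{A,B}\times\cK^{A',B'}$ to $\sigma^{pk}\cE^{A+A',B+B'}$. For $G=G_1+\Psi$ we have $G\in\cK^{0,B_0}$ and $r^{2k}+|G|^2\simeq s^{2k}$ near the origin. Hence $M(G)\in\cO(\sigma^{pk}\eta^{B_0}s^{-2k})$, without the factor $\eta^{B_0}$ if $\Psi=0$, and $M^{(j)}(G)\in\cO(s^{-k(j+1)})$. Since $\sigma^{pk}=\eta^ks^k$, the product rule gives (a) and (c).

In (b), all terms of $\cL\phi$ that do not contain $\dd\phi$ lie in $\cE^{A+2,B}$. The terms that do contain it agree with $\cH\phi$ up to $\cO(\tau^2)\dd\phi$, because $G_1-b^k\in\cO(\sigma^{pk}\tau^2)$.
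\end{proof}

The next lemma solves the flat Schr\"odinger equation in a class of symbols. On $\RR^n\times(-\infty,0]$, let $S^m$ consist of the functions with $|\partial^\nu f|\lesssim\sigma^{m-|\nu|}$ near the origin, where $|\nu|$ counts time derivatives twice.

\begin{lemma}\label{lem:flat}
Let $m>0$ be a non-integer and $f\in S^{m-2}$. Then there is $g\in S^m$ with $(i\partial_t+\Delta)g=f$ near the origin. Rotational symmetries of $f$ are inherited by $g$.
\end{lemma}

\begin{proof}
Cut off $f$ and write it as $\sum_{j\ge0}f_j$, with $f_j$ supported where $\sigma\simeq2^{-j}$. Let $g_j$ be the solution with source $f_j$ that vanishes for very negative $t$. By scaling, $|\partial^\nu g_j|\lesssim2^{-j(m-|\nu|)}(1+2^j\sigma)^{-n'}$ for every $n'$. Let $P_j$ be the Taylor polynomial of $g_j$ at the origin of parabolic degree $\lfloor m\rfloor$. It solves the homogeneous equation, since $f_j$ vanishes near the origin. Put $g=\sum_j(g_j-P_j)$.

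If $2^j\sigma\le1$, Taylor's theorem gives
\[
|\partial^\nu(g_j-P_j)|\lesssim2^{-j(m-|\nu|)}(2^j\sigma)^{\max(\lceil m\rceil-|\nu|,0)}.
\]
If $2^j\sigma\ge1$, then $|\partial^\nu P_j|\lesssim2^{-j(m-\lfloor m\rfloor)}\sigma^{\lfloor m\rfloor-|\nu|}$. As $m$ is not an integer, all the resulting series are geometric and sum to $O(\sigma^{m-|\nu|})$.
\end{proof}

\begin{lemma}\label{lem:parametrix}
Let $(A,B)=(A_0+j,B_0+j)$ for an integer $j\ge0$. On $t\le0$, for every $f\in\cE^{A,B}$ there is $\phi\in\cK^{A,B}$ with $\cL\phi-f\in\cE^{A+1,B+1}$.
\end{lemma}

\begin{proof}
We first show that if $A'\in\{A,A+2,\dots\}$ and $f\in\cE^{A',B}$, then some $\phi\in\cK^{A',B}$ satisfies $\cL\phi-f\in\cE^{A'+2,B}$. In the region $r\gtrsim\rho$ we have $\tau\simeq1$ and the first index plays no role. We may thus assume that $f$ is supported in $r\le2\rho$. There its weight is a power of $\rho$ times $s^\gamma$, where $\gamma=A'-B$ is a positive non-integer.

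If $\gamma<2k-2$, put $f_0=\int\mu f\,dr\big/\int\mu\chi(r/\rho)\,dr$. This is a symbol in $(z,t)$ of order $pk-2+(p-1)A'$. Lemma~\ref{lem:flat} gives $\beta\in S^{p+(p-1)A'}$ with $kb^{k-1}D\beta=f_0$. Let
\[
\phi_0=\chi(r/\rho)\,\frac d{dv}\Big|_{v=0}G_1[b+v\beta]\in\cK^{A',A'}.
\]
Differentiating~\eqref{eq:identity} shows that $\cL\phi_0-\chi(r/\rho)f_0\in\cE^{A'+2,A'}$. After subtracting this contribution, we may assume that $\int\mu f\,dr=0$. For either range of $\gamma$, Lemma~\ref{lem:inverse} now gives $\phi=\chi(r/\rho)\cH^{-1}f\in\cO(w_{A'+2,B})$, and Lemma~\ref{lem:mapping}(b) proves the claim.

We iterate this step. All but finitely many of the corrections $\phi_i$ lie in $\cO(w_{A+2i+2,B})$. We sum these asymptotically as $\sum_i\chi(\tau/\epsilon_i)\phi_i$, with $\epsilon_i\to0$ sufficiently fast. This reduces the lemma to the case where $f\in\cE^{A',B}$ for every $A'$.

On the support of $\chi(r/\sigma^p)$ we have $\eta\simeq1$, so $\chi(r/\sigma^p)f\in\cE^{A+1,B+1}$ and this part can be dropped. The rest is $O((r/\sigma)^n)$ relative to $\sigma^{pk-2+(p-1)B}$, for every $n$ and with derivatives. Regarded as a function of $(y,z,t)$ that is radial in $y\in\RR^{2k+2}$, the quotient $r^{-2k}f$ therefore belongs to $S^{m-2}$ with $m=pk-2k+(p-1)B$. We have
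\[
L_0(r^{2k}\psi)=r^{2k}\Big(D+\partial_r^2+\frac{2k+1}r\partial_r\Big)\psi .
\]
So Lemma~\ref{lem:flat} gives $\phi=r^{2k}\psi\in\cK^{B+2k-2,B}$ with $L_0\phi=f$. By Lemma~\ref{lem:mapping}(a), $\cL\phi-f\in\cE^{B+2k-2,B+2k}\subset\cE^{A+1,B+1}$.
\end{proof}

The approximate solution will also serve as a background for $t>0$, so we define it for both signs of $t$.

\begin{theorem}[Backward approximate solution]\label{thm:backward}
There is $\Psi\in\cK^{A_0,B_0}$, defined for both signs of $t$, such that $G^\flat=G_1+\Psi$ has $E(G^\flat)\in\cE^{A_0,B_0}$, and $E(G^\flat)\in\cO(\sigma^n)$ on $t\le0$ for every $n$. Moreover, there is a smooth map $U^\flat\colon(\RR^3\times[-T,T])\setminus\{(0,0)\}\to\SSS$ such that
\begin{enumerate}
\item[(i)] $U^\flat=\cS(G^\flat/\zeta^k)$ for $|x|\le|t|^{1/(2p)}$, and $U^\flat=u_\infty$ for $|x|\ge1$;
\item[(ii)] $U^\flat$ and $\Gamma(U^\flat)$ belong to $\cO(1)$, and $U^\flat\in C([-T,T],H^1_*)$;
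\item[(iii)] $\cF(U^\flat)=O(t^\infty)$ for $t<0$, and also in the region where $t>0$ and $\sigma\ge t^{1/4}$.
\end{enumerate}
In particular, on $[-T,0)$ the map $U^\flat$ is an approximate solution of every order, and $\|\nabla U^\flat\|_\infty\simeq|t|^{-p/2}$.
\end{theorem}

\begin{proof}
Work first on $t\le0$, starting from $\Psi_0=0$. Suppose that $\Psi_j\in\cK^{A_0,B_0}$ and $E(G_1+\Psi_j)\in\cE^{A_0+j,B_0+j}$. Lemma~\ref{lem:parametrix} gives $\phi_j\in\cK^{A_0+j,B_0+j}$ that cancels this error at the linear level. By Lemma~\ref{lem:mapping}(c), the function $\Psi_{j+1}=\Psi_j+\phi_j$ has error in $\cE^{A_0+j+1,B_0+j+1}$. Each step gains a factor $\sigma^{p-1}$, and we let $\Psi=\sum_j\chi(\sigma/\epsilon_j)\phi_j$ be an asymptotic sum.

We extend $\Psi$ to $t>0$ by Seeley's formula~\cite{Seeley} on the time scale $|x|^2$,
\[
\Psi(x,t)=\sum_ja_j\chi(2^jt/|x|^2)\Psi(x,-2^jt),
\]
where $\sum_j|a_j|2^{jl}<\infty$ and $\sum_ja_j(-2^j)^l=1$ for all $l\ge0$. The weights at the points involved are comparable, so $\Psi\in\cK^{A_0,B_0}$. Lemma~\ref{lem:mapping} then gives $E(G^\flat)\in\cE^{A_0,B_0}$.

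For a small $\epsilon>0$ and $T\ll\epsilon^2$, put
\[
U_0=\cS\Big(\frac{\chi(|x|/\epsilon)G^\flat+1-\chi(|x|/\epsilon)}{\chi(|x|/2\epsilon)\,\zeta^k}\Big).
\]
The numerator and denominator have no common zero except the origin, since $G^\flat=b^k(1+o(1))$ on the axis and $b(z,0)=z^p\ge0$. Near the origin, $\zeta^k$ and $G^\flat$ lie in $\cO(s^k)$ and are jointly bounded below by a multiple of $s^k$. Hence $U_0\in\cO(1)$. By~\eqref{eq:identity} we have $Q(G^\flat)\in\sigma^{pk}\cE^{A_0,2B_0}$, which gives $\Gamma(U_0)\in\cO(\tau\eta\sigma^{-2})\subset\cO(1)$. Since $|G^\flat|\lesssim\eta s^k$, we also have $|\nabla U_0|\lesssim1+\eta/s$. Each slice $z=\text{const}$ therefore has bounded energy, and $U_0$ is continuous in $H^1$.

On $t\le0$ the error $\cF(U_0)$ vanishes to infinite order at the origin. It is thus a smooth, compactly supported function there. We remove its Taylor coefficients at $t=0$ recursively. Adding $t^{j+1}g_{j+1}(x)$ to the map changes the error by $(j+1)t^jg_{j+1}+O(t^{j+1})$, and each $g_j$ obtained in this way is smooth and flat at $x=0$. By Borel's lemma there is a smooth $g$, supported in $|x|\le1$ and flat at the origin, with $g(\cdot,0)=0$ and such that $\cF(U_0+g)$ vanishes to infinite order on $t=0$.

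Since $\partial_t|U_0+g|^2=2(U_0+g)\cdot\cF(U_0+g)$, we have $|U_0+g|=1+O(t^\infty)$. We replace $g$ by $(1-\chi(|x|/|t|^{1/(2p)}))g$ and normalize to unit length. Both operations change the map by $O(t^\infty)$, and we call the result $U^\flat$. Properties (i) and (ii) are clear. Property (iii) follows from Taylor's theorem in $t$, since for $t>0$ each time derivative costs at most $\sigma^{-2}$.
\end{proof}

\section{Forward solution near the neck}\label{sec:neck}

From now on $t>0$. Put
\[
\delta=\frac{11}{20p},\qquad R=t^{-1/1000},\qquad Y=r/\lambda .
\]
We work in the tube $|z|\le2t^\delta$, $Y\le8R$. In it, $t^{p/2}\lesssim\lambda\lesssim t^{11/20}$, $\sigma\simeq\rho$ and $U^\flat=\cS(G^\flat/\zeta^k)$. We use two classes of functions, the second of which allows oscillation:
\begin{align*}
\phi\in\cA(w)&\iff|\partial_y^\beta\partial_z^j\partial_t^l\phi|\lesssim w\,s^{-|\beta|}\rho^{-j}t^{-l},\\
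\phi\in\cB(w)&\iff|\partial_y^\beta\partial_z^j\partial_t^l\phi|\lesssim w\,s^{-|\beta|}(\rho/t)^{j+2l}.
\end{align*}
Then $\cO(w)\subset\cA(w)\subset\cB(w)$ and $e^{\pm i\theta}\in\cB(1)$. We write $\phi\in\cB_1(w)$ if both $\phi$ and $\dd\phi$ are in $\cB(w)$. Since $\tau^{-\iota}\eta^{-2\iota}\lesssim R$, Theorem~\ref{thm:backward} gives
\begin{equation}\label{eq:Psi}
b^{-k}\Psi,\quad\rho^2b^{-k}\dd\Psi,\quad b^{-k}G^\flat-1\ \in\ \cA(R^3\lambda^2\rho^{-2}).
\end{equation}

We normalize the error as $\tilde E(G)=E(G)/(kb^{k-1})$. If $|G|\simeq\lambda^k$, then~\eqref{eq:sizes} bounds the $L^2_y$ norm of $\cF$ on a slice of the tube by $\sup|\tilde E(G)|$. Our goal is to make this $O(t^{1.9p-C})$.

The $y$-derivatives enter $E$ only through $\dd G$ and $r\partial_r\dd G$. Consequently, if $|G|\simeq\lambda^k$, $b^{-k}G\in\cB(1)$ and $b^{-k}\dd G\in\cB(t^{-C})$, then for $\phi_i\in\cB_1(w_i)$,
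\begin{equation}\label{eq:null}
\tilde E'(G)[b^{k-1}\phi_1]\in\cB(t^{-C}w_1),\qquad\tilde E''(G)[b^{k-1}\phi_1,b^{k-1}\phi_2]\in\cB(t^{-C}w_1w_2/\lambda).
\end{equation}

\subsection{The first approximation and its tail}

We start from $G^{\rm I}=G_1[b^\omega]+\Psi$.

\begin{lemma}\label{lem:first}
We have $\tilde E(G^{\rm I})\in\cB(t^{-C}\lambda^3\vartheta)$. On each side of $z=0$,
\[
\tilde E(G^{\rm I})\in e^{i\theta}g_++e^{-i\theta}g_-+\cB(t^{-C}\lambda^3\vartheta^2),\qquad\text{with }g_\pm\in\cA(t^{-C}\lambda^3\vartheta).
\]
\end{lemma}

\begin{proof}
We treat $z\ge0$. The other side is the same, because $G_1[b^\omega]=G_1[b^\omega/\omega]$. For $0\le v\le1$ let $b_v=b(1+ve^{i\theta}c_+)$ and $\Phi(v)=\tilde E(G_1[b_v]+\Psi)$. Then $Db_v=0$ and $|b_v|\simeq\lambda$. The expression $\Phi(v)$ is a smooth function of the quantities
\[
v(\rho\partial_z)^j(\rho^2\partial_t)^l(e^{i\theta}c_+),\qquad j+2l\le3,
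\]
which belong to both $\cB(1)$ and $e^{i\theta}\cA(t^{-C}\vartheta)$. By~\eqref{eq:identity} and~\eqref{eq:Psi}, each term of $\Phi$ contains a factor $r^2$ or a factor involving $\Psi$. So this function, and its derivatives with respect to those quantities, lie in $\cA(t^{-C}\lambda^3)$. It follows that $\Phi'(0)$ has the form $e^{i\theta}g_++e^{-i\theta}g_-$ and that $\Phi''(v)\in\cB(t^{-C}\lambda^3\vartheta^2)$.

Finally, $\Phi(0)=\tilde E(G^\flat)$ lies in $\cO(R^3\lambda^3\rho^{-4})$, and its Taylor coefficients at $t=0$ are flat at the origin. Taylor's theorem bounds it by $t^{-C}\lambda^3(t/\rho^2)^n+\rho^n$ for every $n$, with derivatives. Since $\rho\lesssim t^\delta$, it lies in $\cB(t^{-C}\lambda^3\vartheta^2)$.
\end{proof}

Let $P\phi=\tilde E'(G^\flat)[kb^{k-1}\phi]$. From the formula for $E$ and~\eqref{eq:Psi} we get
\begin{equation}\label{eq:P}
P\phi=\cH\phi+D\phi+\frac{b_z}b\,\nu\,\phi_z+c_1\phi+c_2\bar\phi+c_3\dd\phi+c_4\phi_z,
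\end{equation}
where $c_1,c_2\in\cA(\rho^{-2})$, $c_3,\rho c_4\in\cA(R^3\lambda^2\rho^{-2})$ and
\[
\nu=2(k-1)-\frac{4k}{1+Y^{2k}}=-\tfrac12\cH(r^2).
\]

\begin{lemma}\label{lem:wkb}
Let $g_\pm\in\cA(t^{-C}\lambda^3\vartheta)$ vanish for $|z|\le t^{2/5}$. Then there are $\alpha_\pm$ that vanish there as well, with $\alpha_\pm,\dd\alpha_\pm\in\cA(t^{-C}\lambda^3\vartheta)$, such that
\[
P(e^{i\theta}\alpha_++e^{-i\theta}\alpha_-)\in e^{i\theta}g_++e^{-i\theta}g_-+\cB(t^{2p})\qquad\text{for }Y\le4R .
\]
\end{lemma}

\begin{proof}
We have
\begin{align*}
e^{-i\theta}D(e^{i\theta}\alpha)&=\frac it\Big(t\partial_t+z\partial_z+\frac12\Big)\alpha+\alpha_{zz},\\
e^{i\theta}D(e^{-i\theta}\alpha)&=-\frac{z^2}{2t^2}\alpha+\frac it\Big(t\partial_t-z\partial_z-\frac12\Big)\alpha+\alpha_{zz}.
\end{align*}
Suppose that $g_\pm\in\cA(w/t)$, where $w=t^e|z|^p$ with $e\ge0$. The given data are of this form, since $\lambda^3\vartheta\simeq t^p|z|^p$ on their support. Let $\chi_1=\chi(Y/4R)$ and $g_0=\int\mu\chi_1g_+\,dr\big/\int\mu\chi_1\,dr$. Define
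\[
\alpha_0(z,t)=-it\int_0^1v^{1/2}g_0(vz,vt)\,dv,\qquad\alpha_1=\cH^{-1}\big(\chi_1(g_+-g_0)\big)+\frac{izb_z}{4tb}\,r^2\alpha_0 .
\]
The first formula solves $\frac it(t\partial_t+z\partial_z+\frac12)\alpha_0=g_0$. It gives $\alpha_0\in\cA(w)$ and preserves the support condition. By Lemma~\ref{lem:inverse}, $\alpha_1\in\cA(R^2\lambda^2w/t)$ and $\dd\alpha_1\in\cA(w/t)$. Where $\chi_1=1$ we have
\[
\cH\alpha_1+\frac it\Big(t\partial_t+z\partial_z+\frac12\Big)\alpha_0+\frac{b_z}b\,\nu\,\frac{iz}{2t}\,\alpha_0=g_+ .
\]
Set $\alpha_+=\alpha_0+\alpha_1$. Let $\alpha_-$ be the solution of $(\cH-z^2/2t^2)\alpha_-=\chi_1g_-$ from Lemma~\ref{lem:resolvent}, so that $\alpha_-\in\cA(tw/z^2)$ and $\dd\alpha_-\in\cA(w/t)$.

The terms of~\eqref{eq:P} that we have not used are of the form $e^{i\theta}g_+'+e^{-i\theta}g_-'$. They are defined on the whole tube, vanish for $|z|\le t^{2/5}$, and satisfy
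\[
g'_\pm\in\cA\Big(R^3\Big(\frac{\lambda^2}t+\frac t{z^2}\Big)\frac wt\Big)\subset\cA\Big(t^{1/20}\,\frac wt\Big).
\]
We repeat the construction with $-g'_\pm$ in place of $g_\pm$ and add the corrections. After $40p$ steps the error lies in $\cB(t^{2p})$.
\end{proof}

We apply the lemma to $-(1-\chi(z/t^{2/5}))g_\pm$, with $g_\pm$ from Lemma~\ref{lem:first}. Put $\phi=e^{i\theta}\alpha_++e^{-i\theta}\alpha_-$ and $G^{\rm II}=G^{\rm I}+kb^{k-1}\phi$. On the support of $\phi$ we have $(G^{\rm I}-G^\flat)/b^{k-1}\in\cB_1(t^{-C}\lambda\vartheta)$. So~\eqref{eq:null} gives
\[
\tilde E(G^{\rm II})\in\tilde E(G^{\rm I})+P\phi+\cB(t^{-C}\lambda^3\vartheta^2).
\]
Define $W=t^{1.9p}\rho^{-1.25p}$. Then $\lambda^3\vartheta^2\simeq t^{2p}\rho^{-p}\lesssim W$ everywhere, and $\lambda^3\vartheta\simeq t^p\rho^p\lesssim W$ for $|z|\le2t^{2/5}$. Therefore
\begin{equation}\label{eq:II}
\tilde E(G^{\rm II})\in\cB(t^{-C}W)\qquad\text{for }Y\le4R .
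\end{equation}

\subsection{Correction at the neck}

The bound~\eqref{eq:II} is good enough at the ends of the tube, but not where $\rho$ is small. We remove this error by adjusting the radius once more.

\begin{lemma}\label{lem:duhamel}
Let $g(z,t)\in\cB(t^{-C}W)$ be supported in $|z|\le2t^\delta$. Then $D\beta=g$ has a solution, smooth for $t>0$, with $|\partial_z^j\partial_t^l\beta|\lesssim t^{-C-j-2l}W$ for $j+2l\le p/2$.
\end{lemma}

\begin{proof}
Let $\beta$ be given by Duhamel's formula from $t=0$, and put $n=5p/4$. The operators $\partial_z$ and $\cG=z+2it\partial_z$ commute with $D$. On $\cB$, both $\cG$ and $t\partial_z$ cost a factor $\rho$, and $t^{1/2}\le\rho\lesssim1$. For $i_1+i_2+2i_3=n$ and $j\le p/2+1$ this gives
\[
\|\partial_z^{i_1+j}\cG^{i_2}g(t)\|_{L^2}\lesssim t^{1.9p-C-i_1-i_3-j}.
\]
The exponent is positive, so the same bound holds for $\beta$. Since $z=\cG-2it\partial_z$, both $z^n$ and $t^{n/2}$ are linear combinations of the operators $t^{i_1+i_3}\partial_z^{i_1}\cG^{i_2}$. Hence $\|\rho^n\partial_z^j\beta\|_{L^2}\lesssim t^{1.9p-C-j}$. Sobolev embedding and the equation give the pointwise bounds. Smoothness follows because $\cG^i\beta\in L^2$ for every $i$.
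\end{proof}

Let $g=E(G^{\rm II})/(k(b^\omega)^{k-1})$ and $\chi_2=\chi(Y/2R)$, and let $g_0$ be the mean of $g$ with respect to $\mu_{b^\omega}\chi_2\,dr$. Define
\[
D\beta=-\chi(z/t^\delta)g_0,\qquad\psi=-\cH_{b^\omega}^{-1}\big(\chi_2(g-g_0)\big),
\]
using Lemmas~\ref{lem:duhamel} and~\ref{lem:inverse}, and put
\[
G^{\rm III}=G_1[b^\omega+\beta]+\Psi+kb^{k-1}\phi+k(b^\omega)^{k-1}\psi .
\]
We have $\psi\in\cB(t^{-C}\lambda^2W)$ and $\dd\psi\in\cB(t^{-C}W)$. Note also that $W/\lambda\lesssim t^{0.775p}$.

We compare the errors of $G^{\rm III}$ and $G^{\rm II}$. By~\eqref{eq:identity}, the change of radius contributes $k(b^\omega)^{k-1}D\beta$. The last term contributes $k(b^\omega)^{k-1}\cH_{b^\omega}\psi$. After normalization, all other terms are $O(t^{-C}(\lambda^2W+W^2/\lambda))$. Indeed, by~\eqref{eq:null} the quadratic terms and the interactions with $\Psi$ and $\phi$ have this size. The remaining linear terms contain a factor $r^2$, or contain $\psi$ without $\dd$, or contain $\dd\psi$ times the relative difference between $G^{\rm II}$ and $(b^\omega)^k$.

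The two main contributions cancel the error of $G^{\rm II}$ up to $(1-\chi(z/t^\delta))g_0$. Since $\lambda^2W+W^2/\lambda\lesssim t^{1.9p}$, and $W\lesssim t^{1.9p-C}$ for $|z|\ge t^\delta$, we conclude that
\begin{equation}\label{eq:III}
|\tilde E(G^{\rm III})|\lesssim t^{1.9p-C}\qquad\text{for }Y\le2R .
\end{equation}

\subsection{Gluing to the background}

Let
\[
G^{\rm IV}=G^\flat+\chi(z/t^\delta)\chi(Y/R)(G^{\rm III}-G^\flat).
\]
Let $\hat U$ equal $\cS(G^{\rm IV}/\zeta^k)$ in the tube and $U^\flat$ outside it. We write $J=U^\flat\times$ for the complex structure on vector fields tangent along $U^\flat$, and $e^{\theta J}=\cos\theta+J\sin\theta$.

\begin{proposition}\label{prop:glue}
The map $\hat U$ satisfies~\eqref{eq:A1} with $m=400$, and $\|\Gamma(\hat U)\|_\infty\lesssim1$. Moreover,
\[
\|\cF(\hat U)-H\|_2\lesssim t^{1.9p-C},\qquad H=e^{\theta J}H_++e^{-\theta J}H_-,
\]
where $H_\pm$ are tangent along $U^\flat$, are supported in $t^\delta\le|z|\le2t^\delta$, $r\le1$, and satisfy
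\begin{equation}\label{eq:H}
|\partial_y^\beta(z\partial_z)^j(t\partial_t)^lH_\pm|\lesssim t^{p-C-0.55|\beta|}.
\end{equation}
For $|z|\ge t^\delta$, the derivatives of $\hat U-U^\flat$ of order at most two are $O(t^{p-C})$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:profiles} and the bounds on the corrections, $G^{\rm IV}$, $\rho\partial_zG^{\rm IV}$ and $t\partial_tG^{\rm IV}$ are $O(\lambda^k)$. Each of the further spatial derivatives needed for~\eqref{eq:A1} costs at most $\max(\lambda^{-1},t^{-1})\lesssim\Lambda^{-1}$. This gives~\eqref{eq:A1}.

Consider first the region outside the tube, or with $Y\ge R$. Where $\hat U=U^\flat$ and $\sigma\ge t^{1/4}$, the error is $O(t^\infty)$. Where $\hat U=U^\flat$ and $\sigma\le t^{1/4}$, we have $\eta\lesssim R^{-1}$, and~\eqref{eq:sizes} bounds the error by $R^{1-k}t^{-1}$. In the part $R\le Y\le2R$ of the tube, both $\cF(\hat U)$ and $\Gamma(\hat U)$ are $O(R^{-k}\lambda^{-2}t^{-C})$. All of these are $O(t^{2p})$, because $k\ge4000p$.

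Now let $Y\le R$. For $|z|\le t^{2/5}$, the identity~\eqref{eq:identity} gives $\lambda^{-2k}|Q(G^{\rm IV})|\lesssim t^{-C}(\lambda^2+W/\lambda)\lesssim1$. For $|z|\ge t^{2/5}$ we have $\lambda^{-2k}|Q(G^{\rm IV})-Q(G^\flat)|\lesssim t^{-C}(\vartheta+W/\lambda)\lesssim1$. Thus $\Gamma(\hat U)$ is bounded. For $|z|\le t^\delta$ the error is controlled by~\eqref{eq:III}.

It remains to treat $t^\delta\le|z|\le2t^\delta$. There $\lambda\simeq t^{11/20}$, so each derivative costs at most $t^{-C}$. Linearizing $G_1[b^\omega]$ in $c_\pm$ gives
\[
\frac{G^{\rm III}-G^\flat}{kb^{k-1}}=\phi^\sharp+O(t^{1.9p-C}),\qquad\phi^\sharp\in e^{i\theta}\cA(t^{p-C})+e^{-i\theta}\cA(t^{p-C}),
\]
and the same estimate holds for derivatives of order at most two. Since $\tilde E(G^\flat)=O(t^\infty)$ here,~\eqref{eq:III} implies $P\phi^\sharp=O(t^{1.9p-C})$. Consequently, for $Y\le R$,
\[
\tilde E(G^{\rm IV})=[P,\chi(z/t^\delta)]\phi^\sharp+O(t^{1.9p-C}).
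\]
We let $H$ be the image of $-ik\,b^{k-1}\zeta^{-k}\chi(Y/R)[P,\chi(z/t^\delta)]\phi^\sharp$ under $d\cS$ at $G^\flat/\zeta^k$. It has the stated form because $d\cS$ takes multiplication by $i$ to $J$. Its contribution from $Y\ge R$ is $O(t^{2p})$, as above.
\end{proof}

\section{Forward solution at infinity}\label{sec:tail}

The error $H$ is the part of the tail that leaves the thin tube. We remove it by solving the linearized equation along the rays $z=ct$. These rays move away from the neck, so the correction never returns to it.

\begin{lemma}\label{lem:rays}
There is a smooth vector field $v$, tangent along $U^\flat$ and supported in $t^\delta\le|z|\le2/t$, with $v\in C^1((0,T],H^\infty)$ and
\[
\|\cF'(U^\flat)v+H\|_2\lesssim t^{2p-C},\qquad\|\nabla^j\partial_t^lv\|_2\lesssim t^{p-C-j-2l}\quad(j+2l\le p/2).
\]
\end{lemma}

\begin{proof}
Let $\DD$ be the covariant derivative along $U^\flat$. It commutes with $J$, and $[\DD_a,\DD_b]=\Omega_{ab}J$ with $\Omega_{ab}=\pm U^\flat\cdot(\partial_aU^\flat\times\partial_bU^\flat)$. Put $V=\frac12|\nabla U^\flat|^2$ and $\Gamma=\Gamma(U^\flat)$, and note that $\Gamma$ anticommutes with $J$. The normal part of $\cF'(U^\flat)v$ is $-v\cdot\cF(U^\flat)$, which is $O(t^\infty)v$ for $|z|\ge t^\delta$. The tangential part is
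\[
\DD_tv-J\big(\DD_y^2+\DD_z^2+V-\Gamma\big)v,
\]
where $\DD_y^2$ is the covariant Laplacian in $y$.

We use the coordinates $(y,c,t)$ with $c=z/t$, and write $\DD_*=\DD_t+c\DD_z$ and $Z=z\DD_z$. These are the covariant versions of $\partial_t$ and $c\partial_c$ in the new coordinates. For $v=t^{-1/2}(e^{\theta J}\alpha_++e^{-\theta J}\alpha_-)$, the tangential part equals $t^{-1/2}(e^{\theta J}g_++e^{-\theta J}g_-)$, where
\begin{align}
g_+&=\big(\DD_*-J(\DD_y^2+V)\big)\alpha_+-J\DD_z^2\alpha_++J\Gamma\alpha_-,\label{eq:plus}\\
g_-&=\tfrac12c^2J\alpha_-+\big(\DD_*-t^{-1}(2Z+1)-J(\DD_y^2+\DD_z^2+V)\big)\alpha_-+J\Gamma\alpha_+.\label{eq:minus}
\end{align}

The region $|z|\ge t^\delta$ is given by $t\ge h$, where $h=|c|^{-1/(1-\delta)}$. On a ray we have $|z|=h^\delta t/h$, so that
\begin{equation}\label{eq:rayint}
\int_h^\infty z^{-2}\,dt\lesssim h^{1-2\delta},\qquad\int_h^\infty|z|^{-pn}\,dt\lesssim h^{1-0.55n}\quad(n\ge1).
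\end{equation}
By Theorem~\ref{thm:backward}(ii), in this region the operators $\partial_y$, $z\partial_z$ and $\partial_t+c\partial_z$ applied to $U^\flat$ or $\Gamma$ cost $|z|^{-p}$, $1$ and $t^{-1}$, respectively. Both functions are constant for $|z|\ge1$.

Let $\cW^a$ be the class of smooth tangent fields supported in $t\ge h$ with
\[
\|\DD_*^l\,Z^j\,\nabla_y^n\alpha\|_{L^2_y}\lesssim h^{a-1.3l-0.2j-0.65n}\qquad\text{for all }l,j,n,
\]
where $\nabla_y^n$ now denotes the tensor of covariant $y$-derivatives. On the support of $H_\pm$ we have $t\simeq h$, so~\eqref{eq:H} gives $t^{1/2}H_\pm\in z^{-2}\cW^{p-C}$.

We claim that for $g\in z^{-2}\cW^a$, the solution of the two-dimensional Schr\"odinger equation
\[
\big(\DD_*-J(\DD_y^2+V)\big)\alpha=g,\qquad\alpha=0\text{ for }t\le h,
\]
lies in $\cW^{a+1-2\delta}$. The operator $J(\DD_y^2+V)$ is skew-adjoint on $L^2_y$, so the undifferentiated bound follows from~\eqref{eq:rayint}. The tensor $A_{j,n}=\nabla_y^nZ^j\alpha$ satisfies the same equation with three kinds of commutator terms.

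The first kind is $A_{j,n}$ with the real antisymmetric matrix $(\Omega_{ab})_{a,b=1,2}$ acting on one of its indices. These terms do not contribute to the energy identity. The second kind consists of multiples of $A_{j,n-i}$ with $i\ge1$, and the third of multiples of $A_{j',n-i}$ with $j'<j$ and $i\ge-1$. Their coefficients are $O(|z|^{-p(2+i)})$, or $O(t^{-1}|z|^{-pi})$ with $i\ge0$ when they come from $\DD_*$. By~\eqref{eq:rayint}, their time integrals are $O(h^{-0.1-0.55i})$. Induction on $j$, and for fixed $j$ on $n$, gives the bounds with $l=0$. The equation then gives the bounds with $l>0$, which proves the claim.

Given $g_\pm\in z^{-2}\cW^a$, let $\alpha_+$ be this solution with $g=g_+$, and let $\alpha_-=-2c^{-2}Jg_-\in z^{-2}\cW^{a+2-2\delta}$. Since $\DD_z^2=z^{-2}(Z^2-Z)$ and $|\Gamma|\lesssim z^{-2}$, all remaining terms in~\eqref{eq:plus} and~\eqref{eq:minus} lie in $z^{-2}\cW^{a+1/2}$. Starting from $g_\pm=-t^{1/2}H_\pm$ and iterating $2p$ times, we obtain $\alpha_\pm\in\cW^{p-C}$ with an error in $z^{-2}\cW^{2p-C}$.

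Finally we multiply $v$ by $\chi(tz)$. On the support of its derivatives we have $|c|\simeq t^{-2}$, and hence $h\lesssim t^2$. So this produces an error $O(t^{2p-C})$. On the support of $v$ we have $h\le t$, and including the phase, a spatial derivative costs at most $h^{-1}$ and a time derivative at most $h^{-2}$. Integration over $|z|\le2/t$ gives the stated bounds.
\end{proof}

\begin{theorem}[Forward approximate solutions]\label{thm:forward}
Let $\omega^k=1$ with $|\omega-1|$ smaller than a positive constant depending only on $p$. Then
\[
U^\omega=\frac{\hat U+v}{|\hat U+v|}
\]
is an approximate solution of order $(400,3.7)$ on $(0,T]$. As $t\to0_+$, it converges to $U^\flat(0)$ in $H^1$ and in $C^2_{\rm loc}(\RR^3\setminus\{0\})$, and it has the rescaled limit in~\eqref{eq:limit}.
\end{theorem}

\begin{proof}
On the support of $v$, the derivatives of $U^\flat$ of order at most two are $O(t^{-C})$, and those of $\hat U-U^\flat$ and $v$ are $O(t^{p-C})$. Since $v\cdot U^\flat=0$, we have $|\hat U+v|^2-1=2(\hat U-U^\flat)\cdot v+|v|^2$. Hence
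\[
\|\cF(U^\omega)-\cF(\hat U)-\cF'(U^\flat)v\|_2\lesssim t^{2p-C}.
\]
Proposition~\ref{prop:glue} and Lemma~\ref{lem:rays} now give
\[
\|\cF(U^\omega)\|_2\lesssim t^{1.9p-C}\le t^{1.85p}=\Lambda^{3.7},
\]
because $C$ is absolute and $p$ is large. They also give~\eqref{eq:A1} and the bound on $\Gamma$.

The maps $\hat U$ and $U^\flat$ differ only where $|x|\lesssim t^\delta$. On each slice of the tube the energy of $\hat U$ is bounded, so its energy in the tube is $O(t^\delta)$. Together with $\|v\|_{H^4}\to0$ and Theorem~\ref{thm:backward}, this proves the convergence. Finally, for bounded $Y$ and $|z|\lesssim t^{1/2}$ we have $v=0$ and $G^{\rm IV}=(b^\omega)^k(1+o(1))$. The rescaled limit follows from the homogeneity of $b^\omega$.
\end{proof}

\end{document}
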